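\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{palatino}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\poly}{poly}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
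\newcommand{\GPE}{\mathrm{GPE}}

\begin{document}

\title{\huge Approximating the Permanent of a Random Matrix with Zero Mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The permanent of a Gaussian matrix can be approximated efficiently when its entries have a small
nonzero mean. At mean zero, the case on which BosonSampling rests, the fastest known way to
approximate it has been to run an exact worst-case algorithm, in essentially $2^n$ steps.
Does it help at all that the input is random and the answer is approximate?

We show that it gives an exponential speedup. Let $\gamma=0.5772\ldots$ be Euler's constant.
We give randomized classical algorithms, running in time $e^{(\gamma+o(1))n}=O(1.782^n)$ and
polynomial space, for two tasks:
\begin{enumerate}
\item \textbf{Gaussian permanent estimation}: approximate the permanent of an $n\times n$ complex
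Gaussian matrix of mean zero, with inverse polynomial relative error and failure probability.
\item \textbf{Approximate BosonSampling}: sample the output of a noiseless Haar-random network with
$n$ photons and $m$ modes, where $m=\omega(n^2)$ is polynomial in $n$, with total variation error
at most $2^{-n^{1/3}}$ on average over the network.
\end{enumerate}
We furthermore show that exponential hardness of Gaussian permanents, if true, is all-or-nothing.
A subexponential algorithm whose output has correlation $e^{-o(n)}$ with the permanent can be
converted, given the value of that correlation, into a subexponential algorithm with error $e^{-o(n)}$.

Our starting point is Glynn's formula, which writes the permanent as an oscillatory integral over a torus.
The main new ingredient is an inequality showing that, for a Gaussian matrix, all but an exponentially
small part of the torus can be discarded, although the integral of the absolute value over the discarded part
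is, on average, exponentially larger than the permanent. A branching process then samples the part that remains.
\end{abstract}

\section{Introduction}

\subsection{Complexity of approximating a random permanent}

For an $n\times n$ matrix $A$, let
\[
\Per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n A_{i,\sigma(i)}.
\]
Computing this polynomial is $\#P$-hard \cite{Val79}. The formulas of Ryser \cite{Rys63} and Glynn \cite{Gly10}
evaluate it in $2^n\poly(n)$ steps, and that bound has proved very hard to improve.
Bj\"orklund \cite{Bjo16} and Li \cite{Li26} saved subexponential factors, and Curticapean \cite{Cur26}
recently reached $(2-10^{-40})^n\poly(n)$ ring operations.

Aaronson and Arkhipov \cite{AA13} conjectured that the permanent stays $\#P$-hard when the input is a complex
Gaussian matrix of mean zero and a small relative error is allowed. This \emph{Permanent-of-Gaussians
conjecture} is the basis of the BosonSampling proposal for quantum advantage. The companion conjecture, that
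the Gaussian permanent is anti-concentrated, is now a theorem of Koehler and Leung \cite{KL26b}.
Hardness is known only for far smaller errors than the conjecture allows \cite{BDFH25}.

Eldar and Mehraban \cite{EM18} approached the conjecture from the algorithmic side. They found that a random
input and an approximate answer, taken together, make the problem easy if the entries have mean
$1/\poly\log\log n$, and they asked what happens as the mean goes to zero. Ji, Jin and Lu \cite{JJL21}
reduced the mean to $1/\poly\log n$, and Koehler and Leung \cite{KL26a} reduced it to $n^{-1/3+\beta}$ for any $\beta>0$.
All three algorithms expand around the all-ones matrix $J$; the first and the third use Barvinok's interpolation
method \cite{Bar16}. That route is blocked before mean zero, because most roots of $z\mapsto\Per(zJ+W)$ have modulus
$\Theta(n^{-1/2})$ when $W$ is Gaussian \cite{KL26a}. At mean zero we know of no earlier algorithm that is
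exponentially faster than the exact ones. See Table~\ref{table:1}.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
mean & running time & reference\\
\hline
$1/\poly\log\log n$ & quasi-polynomial & \cite{EM18}\\
$1/\poly\log n$ & quasi-polynomial & \cite{JJL21}\\
$n^{-1/3+\beta}$ & polynomial & \cite{KL26a}\\
\hline
$0$ & $(2-10^{-40})^n\poly(n)$, exact & \cite{Cur26}\\
$0$, or any $o(n^{-1/2})$ & $O(1.782^n)$ & this paper\\
\hline
\end{tabular}
\caption{Approximating the permanent of a typical complex Gaussian matrix with unit variance,
to inverse polynomial relative error.}
\label{table:1}
\end{table}

\subsection{A Monte Carlo perspective}\label{sec:mc}

Let $W$ have independent standard complex Gaussian entries, and put $Z=\Per(W)/\sqrt{n!}$, so that $\E|Z|^2=1$.
For a vector of phases $y\in\T^n$ let
\begin{equation}\label{eq:F}
\chi(y)=\prod_{j=1}^n y_j,\qquad c(y)=\frac{Wy}{\sqrt n},\qquad F(y)=\prod_{i=1}^n c_i(y).
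\end{equation}
Averaging against $\ol{\chi(y)}$ over uniform $y$ extracts the coefficient of $y_1\cdots y_n$. Hence
\begin{equation}\label{eq:glynn}
Z=\sqrt{\lambda}\;\E_y\big[\,\ol{\chi(y)}F(y)\big],\qquad \lambda:=\frac{n^n}{n!}\le e^n .
\end{equation}
This is the torus form of Glynn's formula. Sampling it gives Gurvits's additive approximation
algorithm \cite{Gur05,AH14}.

For a relative approximation, sampling looks worse than exact computation. We have $\E|F|^2=1$, so the empirical
mean needs about $e^n$ samples. Importance sampling does not close the gap. Its best variance is governed by
$\lambda(\E|F|)^2$, which is about $(\pi e/4)^n>2.13^n$.

\subsection{Main results}

\begin{theorem*}[Informal statement of Theorem~\ref{thm:main} and Corollary~\ref{cor:gpe}]
The permanent of an $n\times n$ complex Gaussian matrix of mean zero can be approximated to inverse polynomial
relative error, with inverse polynomial failure probability, in time $e^{(\gamma+o(1))n}$.
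Here $e^\gamma=1.7810\ldots$.
\end{theorem*}

The error and the failure probability may in fact be as small as $e^{-o(n)}$, and the mean may be any
$\mu=o(n^{-1/2})$. The guarantee we prove is in mean square, which lets us pass from estimation to sampling.

\begin{theorem*}[Informal statement of Theorem~\ref{thm:bs}]
BosonSampling with $n$ photons in a Haar-random network of $m=\omega(n^2)$ modes can be simulated classically in time
$e^{(\gamma+o(1))n}\poly(m)$, with average total variation error at most $2^{-n^{1/3}}$.
\end{theorem*}

The standard benchmark in this regime is the exact sampler of Clifford and Clifford \cite{CC18}, which takes
$O(n2^n+\poly(m))$ steps. Their later exponential improvement \cite{CC24} relies on repeated rows and applies when $m=O(n)$.

We do not settle the Permanent-of-Gaussians conjecture, since our running times are still exponential.
One can ask whether a much weaker kind of approximation might be possible in subexponential time.
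Our last result says that this would be no easier than the full problem.

\begin{theorem*}[Informal statement of Theorem~\ref{thm:amp}]
Suppose that some algorithm running in time $2^{o(n)}$ has correlation $\alpha$ with $Z$, where $|\alpha|\ge e^{-o(n)}$.
Given $\alpha$, one can approximate Gaussian permanents to inverse polynomial relative error in time $2^{o(n)}$.
\end{theorem*}

\subsection{Typical values of a random integrand}

Fix $y$. The numbers $|c_i(y)|^2$ are independent with density $e^{-x}$. The second moment $\E|F|^2$ is carried
by a different law, in which they have density $xe^{-x}$. Under that law $\ln|F|^2$ concentrates at
\[
n\int_0^\infty x\ln x\;e^{-x}\,dx=(1-\gamma)n .
\]
By Markov's inequality, $|F(y)|^2$ is this large on at most an $e^{-(1-\gamma)n}$ fraction of the torus, on average.
If we could ignore all other points, then only $e^n\cdot e^{-(1-\gamma)n}=e^{\gamma n}$ of the $e^n$ samples would
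have to be evaluated.

It is far from clear that we can. The other points carry almost all of $\E|F|$, and $\sqrt\lambda\,\E|F|$ is exponentially
large. The permanent is what survives an exponential cancellation, and cutting the domain along a hard threshold
might destroy that cancellation. We prove that it does not. For \emph{every} square-integrable function $h$,
\begin{equation}\label{eq:intro-key}
\E_W\Big|\E_y\big[\,\ol{\chi(y)}\,h(c(y))\big]\Big|^2\;\le\;\frac{n!}{n^n}\;\E|h(c)|^2 .
\end{equation}
Equality holds for $h(c)=\prod_i c_i$. So the integrand of the permanent is the one with the \emph{least} cancellation, and the
discarded piece cancels at least as well as the whole. The error from discarding a set is therefore controlled by its
share of $\E|F|^2$.

The proof of \eqref{eq:intro-key} expands $h$ in complex Hermite polynomials, as Kalai and Kindler \cite{KK14} did for the
squared permanent in their study of noise sensitivity. The eigenvalues that arise turn out to be balls-in-bins probabilities.

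\subsection{From truncation to an algorithm}

Drawing $e^n$ points and keeping the good ones would save nothing. We instead choose the coordinates of $y$ block by block,
in a tree. Each block of $k$ coordinates multiplies the population by $e^k$. After each block we compute the second
moment of $F$ conditioned on the partial sums seen so far, and remove the nodes where it is too small.
One threshold, linear in the depth on a logarithmic scale, keeps the population below $e^{(\gamma+o(1))n}$ at all
depths and loses almost none of $\E|F|^2$. A block version of \eqref{eq:intro-key} bounds both the bias and the variance.

Branching with pruning is a classical Monte Carlo device \cite{AV94,Gra97}, and Chatterjee and Diaconis \cite{CD18}
showed that sample sizes in importance sampling are governed by a relative entropy, as $1-\gamma$ is here.
Bj\"orklund, Husfeldt and Lyckberg \cite{BHL17} skip terms of Ryser's formula that vanish exactly modulo a prime power.
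What is new here is that terms which are not small in total can be dropped from an oscillatory integral.

\subsection{Discussion and future work}

\subsubsection{Implications for BosonSampling}

Any quantitative form of the Permanent-of-Gaussians conjecture must have exponent at most
$\gamma\log_2e<0.833$ in base two. The same holds for the cost of approximate BosonSampling on Haar-random networks
with $m=\omega(n^2)$, even with no photon loss and no distinguishability.
These are asymptotic statements. We have not optimized the subexponential factors, and we make no claim about
experiments of present size.

\subsubsection{Reducing the exponent}

The saving $1-\gamma$ comes from the fluctuations of the row sums $c_i$. The columns are treated obliviously, and it
would be interesting to obtain a similar saving from them. The main open question is whether time $2^{o(n)}$ is
possible. The recently announced subexponential algorithms for sparse counting problems (see \cite{KKN26} for a
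statement) do not apply to a dense matrix in any way we know. By Theorem~\ref{thm:amp} it would suffice to reach
correlation $e^{-o(n)}$.

\section{Preliminaries}

\subsection{Notation}

We write $\cN(\mu,1,\C)^{n\times n}$ for the law of a matrix with independent complex Gaussian entries of mean $\mu$
and variance $1$. A \emph{standard} Gaussian vector or matrix has mean $0$. The unit circle is $\T$, and $\E_y$ is the
average over independent uniform phases. For a phase vector of any length, $\chi$ is the product of its coordinates.
We keep $Z$, $c$, $F$ and $\lambda$ from Section~\ref{sec:mc}. Put
\begin{equation}\label{eq:p}
p(k):=\frac{k!}{k^k},\qquad\text{so that}\qquad e^{-k}\le p(k)\le e\sqrt k\,e^{-k}.
\end{equation}
Running times count arithmetic operations, comparisons and random draws. Remark~\ref{rem:bits} discusses finite precision.

\begin{definition}[$\GPE^\mu_\times$ \cite{AA13,EM18}]
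Given $A\sim\cN(\mu,1,\C)^{n\times n}$ and $\eps,\delta\in(0,1)$, output a number $Q$ such that
$|Q-\Per(A)|\le\eps|\Per(A)|$ with probability at least $1-\delta$ over $A$ and the algorithm's coins.
\end{definition}

\subsection{Gaussian facts}

\begin{fact}[{\cite[Section 8]{AA13}}]\label{fact:moments}
For standard Gaussian $W$, we have $\E|Z|^2=1$ and $\E|Z|^4=n+1$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{KL26b}}]\label{fact:anti}
There is an absolute constant $C_0\ge1$ such that $\Pr(|Z|\le\eta)\le C_0n\eta^2$ for all $n$ and $\eta>0$.
\end{fact}

\begin{fact}[Complex Hermite expansion \cite{Ito52}]\label{fact:hermite}
The space $L^2(\C^d)$ with the standard Gaussian measure is an orthogonal sum of subspaces $H_{a,b}$, $a,b\ge0$.
Each is invariant under unitary changes of variable, and $H_{a,0}$ consists of the homogeneous holomorphic polynomials of
degree $a$. If $u,g$ are independent standard Gaussian vectors, $|q|\le1$ and $h\in H_{a,b}$, then
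\[
\E_g\,h\big(qu+\sqrt{1-|q|^2}\,g\big)=q^a\bar q^{\,b}\,h(u).
\]
\end{fact}

The space $H_{a,b}$ is spanned by the coefficients of bidegree $(a,b)$ in $(\alpha,\beta)$ of
$\exp(\alpha\cdot u+\beta\cdot\bar u-\alpha\cdot\beta)$. The displayed identity follows by averaging this generating function.

\section{Glynn's integrand as a random function}

\subsection{The cancellation inequality}

\begin{lemma}[Cancellation]\label{lem:key}
Let $G$ be a $d\times k$ standard Gaussian matrix and let $h\in L^2(\C^d)$. Then
\[
\E_G\Big|\E_{y\in\T^k}\Big[\,\ol{\chi(y)}\;h\big(Gy/\sqrt k\big)\Big]\Big|^2\le p(k)\,\|h\|^2 .
\]
\end{lemma}

\begin{proof}
Write $h=\sum h_{a,b}$ with $h_{a,b}\in H_{a,b}$. Fix $y,y'\in\T^k$, and put $v_j=y_j\bar y_j'$ and $q=\frac1k\sum_jv_j$.
The vectors $u=Gy/\sqrt k$ and $u'=Gy'/\sqrt k$ are standard Gaussian, and $u=qu'+\sqrt{1-|q|^2}\,g$ with $g$ standard Gaussian
and independent of $u'$. By Fact~\ref{fact:hermite},
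\[
\E_G\big[h(u)\ol{h(u')}\big]=\sum_{a,b}q^a\bar q^{\,b}\,\|h_{a,b}\|^2,
\]
and the series converges absolutely. When $y,y'$ are independent and uniform, $v$ is uniform on $\T^k$, and
$\ol{\chi(y)}\chi(y')=\ol{\chi(v)}$. So the left side of the lemma equals
\[
\sum_{a,b}\theta_{a,b}\,\|h_{a,b}\|^2,\qquad\theta_{a,b}:=\E_v\big[\,\ol{\chi(v)}\,q^a\bar q^{\,b}\big].
\]
It remains to show $0\le\theta_{a,b}\le p(k)$.

Throw $a$ red and $b$ blue balls independently and uniformly into $k$ bins. Let $R_j$ and $B_j$ count the balls of each
color in bin $j$. Expanding the powers shows that $q^a\bar q^{\,b}$ is the expectation of $\prod_jv_j^{R_j-B_j}$ over the balls.
Therefore
\[
\theta_{a,b}=\Pr\big(R_j-B_j=1\text{ for every }j\big).
\]
This is zero if $a<k$. If $a\ge k$, condition on all the balls except $k$ red ones. The event then prescribes the
occupation numbers $(s_1,\dots,s_k)$ of those $k$ balls. Any prescription has probability $0$ or
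$k!/(k^k\prod_js_j!)$, which is at most $p(k)$.
\end{proof}

Split the columns of $W$ into consecutive blocks of sizes $k_1,\dots,k_L\ge1$. Let $W_b$ and $y^b$ be the parts of $W$
and $y$ that belong to block $b$, and put $u_b=W_by^b/\sqrt{k_b}$. For each fixed $y$, the vectors $u_1,\dots,u_L$ are independent
standard Gaussians.

\begin{corollary}\label{cor:block}
For every $h\in L^2((\C^n)^L)$,
\[
\E_W\Big|\E_y\big[\,\ol{\chi(y)}\,h(u_1,\dots,u_L)\big]\Big|^2\le\|h\|^2\prod_{b=1}^Lp(k_b).
\]
The same bound holds for any subset of the blocks, with $y$ and the product restricted to that subset.
\end{corollary}

\begin{proof}
Condition on $W_2,\dots,W_L$ and apply Lemma~\ref{lem:key}, with $G=W_1$, to the function
\[
u\longmapsto\E_{y^2,\dots,y^L}\Big[\prod_{b\ge2}\ol{\chi(y^b)}\;h(u,u_2,\dots,u_L)\Big].
\]
This yields the factor $p(k_1)$ and replaces $u_1$ by an independent standard Gaussian $u$. Now fix $u$ and use induction on the
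number of blocks. The argument does not depend on which blocks are present.
\end{proof}

\subsection{Paths that carry the second moment}

Let $n_b=k_1+\dots+k_b$ and $\tau_b=n_b/n$, with $n_0=0$. Define the partial sums and the potential
\begin{equation}\label{eq:V}
c^{(b)}=\frac1{\sqrt n}\sum_{a\le b}W_ay^a=\sum_{a\le b}\sqrt{\frac{k_a}n}\,u_a,
\qquad V_b=\prod_{i=1}^n\Big(|c_i^{(b)}|^2+1-\tau_b\Big).
\end{equation}
For fixed $y$, the coordinates of $c-c^{(b)}$ are independent complex Gaussians of mean $0$ and variance $1-\tau_b$, and they are
independent of $u_1,\dots,u_b$. Thus
\begin{equation}\label{eq:mart}
V_b=\E\big[\,|F|^2\;\big|\;u_1,\dots,u_b\big],\qquad\E V_b=1 .
\end{equation}

\begin{definition}[The test]
Fix $0<t<2n$. We say that $y$ \emph{passes test $b$} if
\[
V_b\ge\exp(n_b-\gamma n-t).
\]
This depends on $y$ only through $y^1,\dots,y^b$.
\end{definition}

We need a numerical estimate, which is proved in Appendix~\ref{app:num}.

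\begin{lemma}\label{lem:num}
Let $X$ have density $e^{-x}$ on $(0,\infty)$. For $0\le\tau\le1$ and $0\le s<1$,
\[
\E(\tau X+1-\tau)^{1-s}\le\exp\big(s(\gamma-\tau)+s^2\big).
\]
\end{lemma}

The next proposition shows that passing is rare, while failing accounts for very little of the second moment.

\begin{proposition}\label{prop:test}
For every fixed $y$ and every $1\le b\le L$:
\begin{enumerate}
\item\label{it:rare} $\Pr_W(y\text{ passes test }b)\le\exp(\gamma n+t-n_b)$.
\item\label{it:mass} $\E_W\big[\,|F|^2\,\one\{y\text{ fails test }b\}\big]\le\exp(-t^2/4n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first item is Markov's inequality with $\E V_b=1$. For the second, let $\vartheta=\exp(n_b-\gamma n-t)$ and
$s=t/2n\in(0,1)$. By \eqref{eq:mart}, the expectation equals
\[
\E\big[V_b\one\{V_b<\vartheta\}\big]\le\vartheta^s\,\E V_b^{1-s}.
\]
The $n$ factors of $V_b$ are independent copies of $\tau_bX+1-\tau_b$. By Lemma~\ref{lem:num}, the right side is at most
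\[
\exp\big(s(n_b-\gamma n-t)+s(\gamma n-n_b)+ns^2\big)=\exp(-st+ns^2)=\exp(-t^2/4n).\qedhere
\]
\end{proof}

\section{Sampling with pruning}

\begin{mdframed}
\begin{algorithm}[Glynn sampling with pruning]\label{alg:main}\leavevmode
\begin{enumerate}
\item \textbf{Input:} a matrix $W\in\C^{n\times n}$ with $n\ge2$, and a precision parameter $\eps\in(0,1)$.

\item \textbf{Parameters:}
\begin{enumerate}
\item $L=\lceil n^{1/3}\rceil$ blocks, of sizes $1\le k_b\le\lceil n/L\rceil$.
\item $\Lambda=(e\sqrt n)^L$, \ $K=\lceil3L\Lambda/\eps^2\rceil$, \ $t=2\sqrt{n\ln K}$.
\item $N_1=K\lceil e^{k_1}\rceil$, and $N_b=\lceil e^{k_b}\rceil$ for $b\ge2$.
\item $M=LK2^L\exp(\gamma n+t+\lceil n/L\rceil)$.
\end{enumerate}
If $t\ge2n$, compute $Z$ exactly by Ryser's formula and stop.

\item \textbf{Main:} Explore the following random tree depth first. A node at depth $b$ holds phases $y^1,\dots,y^b$.
The root is alive. A live node at depth $b-1<L$ generates $N_b$ children, each of which appends an independent uniform
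$y^b\in\T^{k_b}$. A child is alive if it passes test $b$.

\item \textbf{Output:} If more than $9(n+1)\eps^{-4}M$ nodes are generated, abort and return $\hat Z=0$. Otherwise return
\[
\hat Z=\frac{\sqrt\lambda}{N_1\cdots N_L}\sum_{\text{live nodes }y\text{ at depth }L}\ol{\chi(y)}\,F(y).
\]
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{claim}[Correctness of Algorithm~\ref{alg:main}]\label{cl:alg}
Let $W$ be standard Gaussian and suppose $t<2n$. Consider the algorithm with the abort rule removed, and let $\tilde Z$ be its output.
Then $\E|\tilde Z-Z|^2\le2\eps^2/3$, and the expected number of generated nodes is at most $M$.
\end{claim}

\begin{proof}
Let
\[
H(y)=F(y)\,\one\{y\text{ passes tests }1,\dots,L\}.
\]
By \eqref{eq:V}, both $F$ and $H$ are functions of $u_1,\dots,u_L$ alone, and $\E_W|H|^2\le1$. By \eqref{eq:p},
\begin{equation}\label{eq:Lambda}
\lambda\prod_{b=1}^Lp(k_b)\le e^n\prod_{b=1}^Le\sqrt{k_b}\,e^{-k_b}\le\Lambda .
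\end{equation}
For the analysis, let dead nodes generate children as well, so that the tree is complete and independent of $W$.
Since $H$ vanishes below a dead node, $\tilde Z/\sqrt\lambda$ is the average of $\ol\chi H$ over all $N_1\cdots N_L$ leaves.

\paragraph{Bias.}
Every leaf holds a uniform $y$. Hence, by \eqref{eq:glynn},
\[
Z-\E[\tilde Z\mid W]=\sqrt\lambda\;\E_y\big[\,\ol{\chi(y)}\,(F(y)-H(y))\big].
\]
Proposition~\ref{prop:test}(\ref{it:mass}) and a union bound over the tests give
$\E_W|F-H|^2\le Le^{-t^2/4n}=L/K$. Corollary~\ref{cor:block} and \eqref{eq:Lambda} now give
\begin{equation}\label{eq:bias}
\E\big|Z-\E[\tilde Z\mid W]\big|^2\le\frac{\Lambda L}K\le\frac{\eps^2}3 .
\end{equation}

\paragraph{Variance.}
For $0\le b\le L$ let
\[
g_b(y^1,\dots,y^b)=\E_{y^{b+1},\dots,y^L}\big[\,\ol{\chi(y)}H(y)\big].
\]
Fix $W$. Telescoping along each path from the root,
\[
\frac{\tilde Z}{\sqrt\lambda}-g_0=\sum_{b=1}^L\frac1{N_1\cdots N_b}
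\sum_{\nu\text{ at depth }b}\big(g_b(\nu)-g_{b-1}(\text{parent of }\nu)\big).
\]
Given all phases at smaller depths, the differences at depth $b$ are independent and have mean zero.
So all the differences are pairwise orthogonal. Each has second moment
$\E_y|g_b|^2-\E_y|g_{b-1}|^2\le\E_y|g_b|^2$. Averaging over $W$,
\[
\E\big|\tilde Z-\E[\tilde Z\mid W]\big|^2\le\lambda\sum_{b=1}^L\frac{\E|g_b|^2}{N_1\cdots N_b}.
\]
To bound $\E|g_b|^2$, condition on $W_1,\dots,W_b$ and $y^1,\dots,y^b$, and apply Corollary~\ref{cor:block} to the remaining blocks.
After removing the conditioning we get
\[
\E|g_b|^2\le\E|H|^2\prod_{a>b}p(k_a)\le\prod_{a>b}p(k_a).
\]
Also $1/(N_1\cdots N_b)\le K^{-1}\prod_{a\le b}p(k_a)$, by \eqref{eq:p}. Using \eqref{eq:Lambda} once more,
\begin{equation}\label{eq:var}
\E\big|\tilde Z-\E[\tilde Z\mid W]\big|^2\le\frac{L\Lambda}K\le\frac{\eps^2}3 .
\end{equation}
The errors in \eqref{eq:bias} and \eqref{eq:var} are orthogonal, which proves the first assertion.

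\paragraph{Size of the tree.}
The complete tree has at most $K2^Le^{n_b}$ nodes at depth $b$. The algorithm generates such a node only if its parent is alive.
By Proposition~\ref{prop:test}(\ref{it:rare}), this has probability at most $\exp(\gamma n+t-n_{b-1})$; for $b=1$ the bound is trivial.
So the expected number of generated nodes at depth $b$ is at most $K2^L\exp(\gamma n+t+k_b)$. The sum over $b$ is at most $M$.
\end{proof}

\section{Approximation of permanents of random matrices of zero mean}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $n\ge2$, $\eps\in(0,1)$ and $\ell=\ln(1/\eps)$. On every input, Algorithm~\ref{alg:main} uses space $\poly(n,\ell)$ and time
\[
\exp\Big(\gamma n+O\big(n^{2/3}\ln n+\sqrt{n\ell}+\ell\big)\Big).
\]
If $W\sim\cN(0,1,\C)^{n\times n}$, its output satisfies
\[
\E\Big|\hat Z-\frac{\Per(W)}{\sqrt{n!}}\Big|^2\le\eps^2 .
\]
\end{theorem}

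\begin{proof}
We have $\ln K=O(n^{1/3}\ln n+\ell)$, and so $t=O(n^{2/3}\ln n+\sqrt{n\ell})$.
If $t\ge2n$, the output is exact and the time is $2^n\poly(n)\le e^t\poly(n)$. Assume $t<2n$.

By Claim~\ref{cl:alg} and Markov's inequality, the algorithm aborts with probability at most $\eps^4/(9(n+1))$.
The Cauchy--Schwarz inequality and Fact~\ref{fact:moments} then give
\[
\E|\hat Z-Z|^2\le\E|\tilde Z-Z|^2+\E\big[|Z|^2\one\{\text{abort}\}\big]
\le\frac{2\eps^2}3+\sqrt{(n+1)\cdot\frac{\eps^4}{9(n+1)}}=\eps^2 .
\]

\paragraph{Run-time.}
Each node costs $O(n^2)$ operations, and the abort rule limits the number of nodes to $9(n+1)\eps^{-4}M+1$.
Since $\ln M=\gamma n+t+O(n^{2/3}+\ell)$, this gives the stated bound.
A depth-first search stores only the current path, a running sum and the counters.
\end{proof}

\subsection{Relative error and small means}

\begin{corollary}\label{cor:gpe}
Let $|\mu|=o(n^{-1/2})$ and $\eps,\delta\ge e^{-o(n)}$. Then $\GPE^\mu_\times$ can be solved in time $e^{(\gamma+o(1))n}$.
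In particular this holds for $\mu=0$ and $\eps,\delta=1/\poly(n)$.
\end{corollary}

\begin{proof}
First let $\mu=0$. Put $\eta^2=\delta/(2C_0n)$, run Algorithm~\ref{alg:main} with precision $\eps\eta\sqrt{\delta/2}$, and output
$\sqrt{n!}\,\hat Z$. By Markov's inequality, $|\hat Z-Z|>\eps\eta$ has probability at most $\delta/2$.
By Fact~\ref{fact:anti}, so does $|Z|\le\eta$. Outside these two events the relative error is at most $\eps$.
The precision used is $e^{-o(n)}$, so the time is $e^{(\gamma+o(1))n}$.

For general $\mu$, the density of $\cN(\mu,1,\C)^{n\times n}$ with respect to $\cN(0,1,\C)^{n\times n}$ has second moment
$\exp(2n^2|\mu|^2)=e^{o(n)}$. Run the algorithm for mean zero with failure probability $\delta^2\exp(-2n^2|\mu|^2)$.
By Cauchy--Schwarz, it fails with probability at most $\delta$ when the mean is $\mu$.
\end{proof}

\begin{remark}[Finite precision]\label{rem:bits}
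The only discontinuous steps are the tests. For fixed $y$, the variable $\ln V_b$ has density at most $1/\tau_b\le n$, because it is a
sum of independent terms that each have this property. The complete tree has $e^{O(n)}K$ nodes. So, except with probability
$e^{O(n)}K\zeta$, no $\ln V_b$ in the tree is within $\zeta$ of its threshold. Rounding the input, the phases and the arithmetic to
$\poly(n,\ln(1/\eps\delta))$ bits therefore leaves all tests unchanged, except with probability much smaller than $\delta$.
Hence Corollary~\ref{cor:gpe} also holds for bit complexity.
\end{remark}

\subsection{Approximate BosonSampling}

Let $A$ consist of the first $n$ columns of an $m\times m$ unitary matrix. For a sequence $r\in[m]^d$ and a set $C$ of $d$ columns,
let $A_{r,C}$ be the $d\times d$ matrix with rows $r_1,\dots,r_d$ and columns $C$. The BosonSampling distribution is
\[
\mathcal D_A(r)=\frac{|\Per(A_{r,[n]})|^2}{n!},\qquad r\in[m]^n .
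\]
The photon counts seen in an experiment are obtained by forgetting the order of $r$.

\begin{theorem}\label{thm:bs}
Let $n\ge2$ and $m\ge4n^2$. There is a randomized algorithm that, given $A$, uses space $\poly(m)$ and time
\[
\poly(m)\cdot\exp\Big(\gamma n+O\big(n^{2/3}\ln n+n^2/\sqrt m\big)\Big),
\]
and whose output distribution $\hat{\mathcal D}_A$ satisfies
$\E_A\|\hat{\mathcal D}_A-\mathcal D_A\|_{\rm TV}\le2^{-n^{1/3}}$ when the unitary matrix is Haar-random.
\end{theorem}

We use the sampler of Clifford and Clifford \cite{CC18}, with estimates in place of exact permanents. We also need the law of a corner of
a Haar-random matrix.

\begin{fact}[\cite{Hua63,Col05}]\label{fact:haar}
If $m\ge2d$, a $d\times d$ submatrix $X$ of a Haar-random $m\times m$ unitary matrix has density
\[
\pi^{-d^2}\prod_{j=1}^d\frac{(m-j)!}{(m-d-j)!}\;\det(I-XX^*)^{m-2d}
\]
on the set $\|X\|\le1$.
\end{fact}

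\begin{proof}[Proof of Theorem~\ref{thm:bs}]
Call a position of a sequence a \emph{repeat} if its value has occurred earlier. Put $s_0=\lceil n^{1/3}\rceil$.

\paragraph{The exact sampler.}
Start with $C=\emptyset$. At step $k=1,\dots,n$, add a uniformly random new column to $C$. With $r=(r_1,\dots,r_{k-1})$, form the vector
\[
P=\big(\Per(A_{r,C\setminus\{j\}})\big)_{j\in C},
\]
and choose $r_k=v$ with probability $|\sum_{j\in C}A_{v,j}P_j|^2/\|P\|^2$. These probabilities sum to one because the columns of $A$ are orthonormal.

After step $k$, the pair $(C,r)$ has probability $\binom nk^{-1}|\Per(A_{r,C})|^2/k!$.
Indeed, if this holds after step $k-1$, then just before $r_k$ is drawn the pair has probability
\begin{equation}\label{eq:cc}
\sum_{j\in C}\binom n{k-1}^{-1}\frac1{n-k+1}\cdot\frac{|P_j|^2}{(k-1)!}=\binom nk^{-1}\frac{\|P\|^2}{k!},
\end{equation}
and Laplace expansion along the new row completes the induction. So the final sequence has law $\mathcal D_A$.

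\paragraph{Repeats are few.}
The function $r\mapsto\Per(A_{r,[n]})/\sqrt{n!}$ is a unit vector in the symmetric subspace of $(\C^m)^{\otimes n}$. This subspace is an
irreducible representation of the unitary group. By Schur's lemma,
\[
\E_A\mathcal D_A(r)=\frac{\prod_vb_v!}{m(m+1)\cdots(m+n-1)},
\]
where $b_v$ is the multiplicity of $v$ in $r$. This is the law of a P\'olya urn. Given the first $k$ values, the next is a repeat with probability
at most $2k/(m+k)\le2n/m$. Hence the probability of more than $s_0$ repeats, averaged over $A$, is at most
\begin{equation}\label{eq:repeats}
\binom n{s_0+1}\Big(\frac{2n}m\Big)^{s_0+1}\le2^{-s_0-1}.
\end{equation}

\paragraph{Estimating the minors.}
Let $m'=m-2n$ and $\Gamma=(m/m')^{n^2}\le\exp(4n^3/m)$. For $d\le n$, the density in Fact~\ref{fact:haar} is at most
$(m/\pi)^{d^2}\exp(-m'\|X\|_F^2)$. So the density of $\sqrt{m'}X$ is at most $\Gamma$ times the standard Gaussian density.
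Run Algorithm~\ref{alg:main} on $\sqrt{m'}X$ with a precision $\eps$ to be chosen, and rescale; for $d\le1$ compute exactly.
By Theorem~\ref{thm:main}, this estimates $\Per(X)$ with mean square error at most
\begin{equation}\label{eq:corner}
\Gamma\eps^2\,d!\,(m')^{-d}.
\end{equation}

Now fix $r\in[m]^d$ with $s\le s_0$ repeats, and a set $C'$ of $d$ columns. Let $r''$ be the subsequence of repeats and $r'$ the rest, which has
distinct entries. We have
\[
\Per(A_{r,C'})=\sum_{S\subseteq C',\,|S|=s}\Per(A_{r'',S})\,\Per(A_{r',C'\setminus S}).
\]
Compute each first factor exactly; it has modulus at most $s!$. Estimate each second factor as in \eqref{eq:corner}.
Since $s!\binom ds\le n^s$, the resulting error $\Delta(r,C')$ satisfies
\[
\E|\Delta(r,C')|^2\le n^{2s}\,\Gamma\eps^2\,d!\,(m')^{-(d-s)},
\]
where the expectation is over $A$ and the coins. At most $n^{2s}m^{d-s}$ sequences have $s$ repeats, and $(m/m')^{d-s}\le\Gamma$. Therefore
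\begin{equation}\label{eq:sum}
\frac1{d!}\sum_{\substack{r\in[m]^d\\\text{at most }s_0\text{ repeats}}}\E|\Delta(r,C')|^2\le(s_0+1)\,n^{4s_0}\,\Gamma^2\eps^2=:\xi^2 .
\end{equation}

\paragraph{The approximate sampler.}
Run the sampler above with $P$ replaced by the vector $\hat P$ of these estimates, using fresh coins at each step.
If $\hat P=0$, choose $r_k$ arbitrarily. If the sequence acquires more than $s_0$ repeats, complete it arbitrarily.

For unit vectors $x,x'$, the distributions $(|x_v|^2)_v$ and $(|x_v'|^2)_v$ are within total variation distance $\|x-x'\|$.
Since the columns of $A$ are orthonormal, the two laws of $r_k$ are thus within distance $2\|P-\hat P\|/\|P\|$.
This bound also holds when $\hat P=0$. Couple the two samplers step by step.
Let $\mathcal E_k$ be the event that $r_1,\dots,r_{k-1}$ has at most $s_0$ repeats in the exact sampler.
The probability that $\mathcal E_k$ holds and the samplers first disagree at step $k$ is at most
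\[
2\,\E\Big[\one_{\mathcal E_k}\frac{\|P-\hat P\|}{\|P\|}\Big]
\le2\left(\E\Big[\one_{\mathcal E_k}\frac{\|P-\hat P\|^2}{\|P\|^2}\Big]\right)^{1/2},
\]
where $(C,r)$ has the law \eqref{eq:cc} and we also average over $A$ and the coins. The factor $\|P\|^2$ in \eqref{eq:cc} cancels the denominator.
So the last expectation is at most
\[
\binom nk^{-1}\sum_{|C|=k}\;\sum_{j\in C}\;\frac1{k!}\sum_{\substack{r\in[m]^{k-1}\\\text{at most }s_0\text{ repeats}}}
\E|\Delta(r,C\setminus\{j\})|^2\le\xi^2,
\]
by \eqref{eq:sum} with $d=k-1$. Summing over $k$ and adding \eqref{eq:repeats},
\[
\E_A\|\hat{\mathcal D}_A-\mathcal D_A\|_{\rm TV}\le2n\xi+2^{-s_0-1}.
\]
Choose $\eps$ so that $2n\xi=2^{-s_0-1}$. The total is then $2^{-s_0}\le2^{-n^{1/3}}$.

\paragraph{Run-time.}
This choice has $\ln(1/\eps)=O(n^{1/3}\ln n+n^3/m)$. The sampler makes at most $n^{s_0+2}$ calls to Algorithm~\ref{alg:main}, on matrices
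of size less than $n$. Its remaining work is $n^{O(s_0)}\poly(m)$. Theorem~\ref{thm:main} and the inequality $n^3/m\le n^2/\sqrt m$ give the stated time.
\end{proof}

\appendix

\section{Weak correlation is as hard as approximation}

\begin{theorem}\label{thm:amp}
Let $f$ be a randomized algorithm with complex output. Suppose that for standard Gaussian $W$,
\[
\E|f(W)|^2\le1\qquad\text{and}\qquad\alpha:=\E\big[f(W)\,\ol{Z}\,\big]\ne0 .
\]
Let $\eps\in(0,1)$, and suppose that $\ell:=\lceil\ln(4/(|\alpha|\eps))\rceil$ is at most $n$. Given $\alpha$, one can compute
$\hat Z$ with $\E|\hat Z-Z|^2\le\eps^2$ using
\[
\poly(n)\cdot\exp\Big(O\big(\sqrt{n\ell}\,\ln(2en/\ell)\big)\Big)
\]
operations and calls to $f$. Each call is made on a standard Gaussian matrix.
\end{theorem}

We first symmetrize $f$, so that its lowest Hermite component is a multiple of the permanent. We then remove the higher components by combining
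different noise levels. The polynomial used for this is the one of Kahn, Linial and Samorodnitsky \cite{KLS96} and of Buhrman, Cleve, de Wolf and
Zalka \cite{BCWZ99}, with different nodes.

\begin{proof}
\textbf{Symmetrization.}
Let $\Pi$ be a uniform permutation matrix and let $D_x,D_y$ be diagonal matrices of uniform phases. Define
\[
f^{\rm sym}(W)=\E\big[\,\ol{\chi(x)\chi(y)}\,f(\Pi D_xWD_y)\big],
\]
where the expectation includes the coins of $f$. Then $\|f^{\rm sym}\|\le1$. Since $Z(\Pi D_xWD_y)=\chi(x)\chi(y)Z(W)$, we have
$\E[f^{\rm sym}\ol Z]=\alpha$. Also $f^{\rm sym}(e^{i\theta}W)=e^{in\theta}f^{\rm sym}(W)$, so by Fact~\ref{fact:hermite},
\[
f^{\rm sym}=\sum_{j\ge0}f_j,\qquad f_j\in H_{n+j,j}.
\]
Each $f_j$ inherits the symmetries of $f^{\rm sym}$. So $f_0$ is a holomorphic polynomial that has degree one in each row and each column and is
invariant under row permutations. It is therefore a multiple of $Z$, and $f_0=\alpha Z$.

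\medskip\noindent\textbf{Noise.}
Put $z_j=e^{-j/n}$. For an integer $a\ge0$ and an independent standard Gaussian matrix $G$, let
\[
\xi_a=\ol{\chi(x)\chi(y)}\;f\Big(\Pi D_x\big(\sqrt{z_a}\,W+\sqrt{1-z_a}\,G\big)D_y\Big).
\]
The argument of $f$ is standard Gaussian, so $\E|\xi_a|^2\le1$. By Fact~\ref{fact:hermite},
\[
\E[\xi_a\mid W]=\sum_jz_a^{\,n/2+j}f_j=e^{-a/2}\sum_jz_j^{\,a}f_j .
\]
Let $\phi(z)=\sum_a\phi_az^a$ be a polynomial with $\phi(1)=1$. Let $\hat\xi_a$ be the average of $N$ copies of $\xi_a$ that are independent given $W$.
We output $\hat Z=\alpha^{-1}\sum_a\phi_ae^{a/2}\hat\xi_a$. Its conditional mean is $Z+\alpha^{-1}\sum_{j\ge1}\phi(z_j)f_j$, and hence
\begin{equation}\label{eq:amp}
\E|\hat Z-Z|^2\le\frac1{|\alpha|^2}\left(\sup_{j\ge1}|\phi(z_j)|^2+\frac1N\Big(\sum_a|\phi_a|e^{a/2}\Big)^2\right).
\end{equation}

\medskip\noindent\textbf{The polynomial.}
Put $B=(2en/\ell)^\ell$ and $D=\lceil\sqrt{n/\ell}\,(\ell+\ln B)\rceil$. With $T_D$ the Chebyshev polynomial, take
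\[
\phi(z)=\prod_{j=1}^\ell\frac{z-z_j}{1-z_j}\cdot\frac{T_D(2z/z_\ell-1)}{T_D(2/z_\ell-1)} .
\]
Since $1-z_j\ge j/2n$ for $j\le n$, we have $\prod_{j\le\ell}(1-z_j)^{-1}\le B$. Since $2/z_\ell-1\ge1+2\ell/n$,
\[
T_D(2/z_\ell-1)\ge\tfrac12\big(1+2\sqrt{\ell/n}\big)^D\ge\tfrac12e^{D\sqrt{\ell/n}}\ge\tfrac12Be^\ell .
\]
Thus $\phi(z_j)=0$ for $1\le j\le\ell$, and $|\phi(z_j)|\le2e^{-\ell}\le|\alpha|\eps/2$ for $j>\ell$.

The roots of $T_D(2z/z_\ell-1)$ are positive, so the absolute values of its coefficients sum to
$T_D(1+2/z_\ell)\le(2+4e)^D$. It follows that $\sum_a|\phi_a|\le2^\ell B(2+4e)^D$. The degree of $\phi$ is $D+\ell$, and both $\ell$ and $\ln B$
are at most $D$. So $\sum_a|\phi_a|e^{a/2}=e^{O(D)}$. Finally $1/(|\alpha|\eps)\le e^\ell$, so some $N=e^{O(D)}$ makes \eqref{eq:amp} at most $\eps^2$.
\end{proof}

As in Corollary~\ref{cor:gpe}, a mean square guarantee yields a solution of $\GPE_\times^0$. So a polynomial-time algorithm with inverse polynomial correlation
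would solve $\GPE^0_\times$, with inverse polynomial $\eps$ and $\delta$, in time $\exp(O(\sqrt n\ln^{3/2}n))$. An algorithm with time $2^{o(n)}$ and
correlation $e^{-o(n)}$ would solve it in time $2^{o(n)}$. In both cases $\alpha$ is supplied as advice.

For example, suppose an algorithm either declines to answer or returns the permanent within relative error $1/2$, and answers with probability
$\rho\ge e^{-o(n)}$. Let $f$ be the phase of its answer, or $0$ if it declines. Then $\mathrm{Re}(f\ol Z)\ge|Z|/2$ whenever it answers.
By Fact~\ref{fact:anti}, $|\alpha|\ge(\rho/4)\sqrt{\rho/(2C_0n)}=e^{-o(n)}$, and the theorem applies.

\section{Proof of Lemma~\ref{lem:num}}\label{app:num}

\begin{proof}
Let $q=1-s\in(0,1]$. The function $x^q$ is concave, so it lies below its tangent at $X$:
\[
(\tau X+1-\tau)^q\le X^q+qX^{q-1}(1-\tau)(1-X).
\]
Here $\E X^q=q\,\E X^{q-1}=\Gamma(1+q)$, where $\Gamma$ is the Gamma function. Taking expectations,
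\[
\E(\tau X+1-\tau)^{1-s}\le\Gamma(2-s)\big(1+(1-\tau)s\big)\le\Gamma(2-s)\,e^{(1-\tau)s}.
\]
The function $\ln\Gamma$ vanishes at $2$ and has derivative $1-\gamma$ there. Its second derivative on $[1,2]$ is at most $\pi^2/6<2$.
Hence $\ln\Gamma(2-s)\le-(1-\gamma)s+s^2$, and the lemma follows.
\end{proof}

\begin{thebibliography}{BCWZ99}

\bibitem[AA13]{AA13}
S.~Aaronson and A.~Arkhipov. The computational complexity of linear optics. \emph{Theory of Computing} 9:143--252, 2013.

\bibitem[AH14]{AH14}
S.~Aaronson and T.~Hance. Generalizing and derandomizing Gurvits's approximation algorithm for the permanent.
\emph{Quantum Information and Computation} 14:541--559, 2014.

\bibitem[AV94]{AV94}
D.~Aldous and U.~Vazirani. ``Go with the winners'' algorithms. In \emph{FOCS}, 1994.

\bibitem[Bar16]{Bar16}
A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem[Bj\"o16]{Bjo16}
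A.~Bj\"orklund. Below all subsets for some permutational counting problems. In \emph{SWAT}, 2016.

\bibitem[BHL17]{BHL17}
A.~Bj\"orklund, T.~Husfeldt and I.~Lyckberg. Computing the permanent modulo a prime power.
\emph{Information Processing Letters} 125:20--25, 2017.

\bibitem[BDFH25]{BDFH25}
A.~Bouland, I.~Datta, B.~Fefferman and F.~Hern\'andez. Exponential improvements to the average-case hardness of BosonSampling.
In \emph{FOCS}, 2025.

\bibitem[BCWZ99]{BCWZ99}
H.~Buhrman, R.~Cleve, R.~de Wolf and C.~Zalka. Bounds for small-error and zero-error quantum algorithms. In \emph{FOCS}, 1999.

\bibitem[CD18]{CD18}
S.~Chatterjee and P.~Diaconis. The sample size required in importance sampling. \emph{Annals of Applied Probability} 28:1099--1135, 2018.

\bibitem[CC18]{CC18}
P.~Clifford and R.~Clifford. The classical complexity of boson sampling. In \emph{SODA}, 2018.

\bibitem[CC24]{CC24}
P.~Clifford and R.~Clifford. Faster classical boson sampling. \emph{Physica Scripta} 99:065121, 2024.

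\bibitem[Col05]{Col05}
B.~Collins. Product of random projections, Jacobi ensembles and universality problems arising from free probability.
\emph{Probability Theory and Related Fields} 133:315--344, 2005.

\bibitem[Cur26]{Cur26}
R.~Curticapean. Get permanent results faster by counting stars. arXiv:2611.03636, 2026.

\bibitem[EM18]{EM18}
L.~Eldar and S.~Mehraban. Approximating the permanent of a random matrix with vanishing mean. In \emph{FOCS}, 2018. arXiv:1711.09457.

\bibitem[Gly10]{Gly10}
D.~Glynn. The permanent of a square matrix. \emph{European Journal of Combinatorics} 31:1887--1891, 2010.

\bibitem[Gra97]{Gra97}
P.~Grassberger. Pruned-enriched Rosenbluth method: simulations of $\theta$ polymers of chain length up to 1\,000\,000.
\emph{Physical Review E} 56:3682--3693, 1997.

\bibitem[Gur05]{Gur05}
L.~Gurvits. On the complexity of mixed discriminants and related problems. In \emph{MFCS}, 2005.

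\bibitem[Hua63]{Hua63}
L.~K. Hua. \emph{Harmonic Analysis of Functions of Several Complex Variables in the Classical Domains}. AMS, 1963.

\bibitem[It\^o52]{Ito52}
K.~It\^o. Complex multiple Wiener integral. \emph{Japanese Journal of Mathematics} 22:63--86, 1952.

\bibitem[JJL21]{JJL21}
Z.~Ji, Z.~Jin and P.~Lu. Approximating permanent of random matrices with vanishing mean: made better and simpler.
In \emph{SODA}, 2021. arXiv:1911.11962.

\bibitem[KLS96]{KLS96}
J.~Kahn, N.~Linial and A.~Samorodnitsky. Inclusion-exclusion: exact and approximate. \emph{Combinatorica} 16:465--477, 1996.

\bibitem[KK14]{KK14}
G.~Kalai and G.~Kindler. Gaussian noise sensitivity and BosonSampling. arXiv:1409.3093, 2014.

\bibitem[KKN26]{KKN26}
T.~Koana, S.~Kumabe and J.~Nederlof. Subexponential-time algorithms for $k$-set cover and Hamiltonicity via containers.
arXiv:2612.05927, 2026.

\bibitem[KL26a]{KL26a}
F.~Koehler and P.~K. Leung. Approximating the permanent of a random matrix with polynomially small mean: zeros and universality.
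arXiv:2604.01367, 2026.

\bibitem[KL26b]{KL26b}
F.~Koehler and P.~K. Leung. Anticoncentration of the permanent in Ginibre ensembles. arXiv:2607.20329, 2026.

\bibitem[Li26]{Li26}
B.~Li. Counting perfect matchings and Hamiltonian cycles faster. In \emph{ICALP}, 2026.

\bibitem[Rys63]{Rys63}
H.~J. Ryser. \emph{Combinatorial Mathematics}. Mathematical Association of America, 1963.

\bibitem[Val79]{Val79}
L.~Valiant. The complexity of computing the permanent. \emph{Theoretical Computer Science} 8:189--201, 1979.

\end{thebibliography}

\end{document}
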